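\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\begin{center}
\Large{The smallest unitary representations\\ of mapping class groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Mod_g$ be the mapping class group of a closed surface of genus $g$. We determine the dimensions of its irreducible projective unitary representations below $c\cdot4^g$, for an absolute constant $c>0$. The only ones in this range with infinite image are the Fibonacci quantum representation and its complex conjugate. For large $g$ these are therefore the smallest projective unitary representations with infinite image. It also follows that unitary local systems of rank less than $c\cdot 4^g$ on the moduli stack of curves have finite monodromy.
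\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

Topological quantum field theory provides finite dimensional projective unitary representations of the mapping class group $\Mod_g$ (see \cite{BHMV}). It was shown in \cite{Fu} that most of them have infinite image, and density theorems were obtained in \cite{FLW} and \cite{LW}. Their dimensions grow exponentially with $g$. This raises the question of how small a unitary representation with infinite image can be.

The classifications of small representations known to us stop at dimensions linear in $g$. For large $g$, linear representations of dimension less than $2g$ are trivial by \cite{FH} and \cite{Ko}, and those of dimension at most $3g-3$ are described in \cite{KSZZ}. For permutation representations the exact minimal degree, which is exponential, was found in \cite{BGP}.

We answer the question for all large $g$. The method is to cut the surface along curves and decompose the representation according to the eigenvalues of the corresponding Dehn twists, that is, of the monodromies around nodal degenerations. If removing a handle produces fewer than four summands, then a twist has at most two eigenvalues. That condition turns out to be rigid enough to reconstruct the representation.

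Let $\Sigma$ be the closed oriented surface of genus $g$. The following irreducible projective unitary representations of $\Mod_g=\Mod(\Sigma)$ appear in the statements:
\begin{itemize}
\item the \emph{theta representation}, or $SU(2)$ quantum representation of level one, of dimension $2^g$;
\item the four \emph{Weil representations} of $\Sp_{2g}(\FF_3)$, of dimensions $(3^g\pm1)/2$;
\item the \emph{Fibonacci representation}, or unitary $SO(3)$ quantum representation at a fifth root of unity. It has dense image (\cite{FLW}, \cite{LW}) and dimension
\begin{align*}
F_g=\left(\frac{5+\sqrt5}{2}\right)^{g-1}+\left(\frac{5-\sqrt5}{2}\right)^{g-1}.
\end{align*}
\end{itemize}
In each of them a nonseparating twist has two eigenvalues, whose ratio has order $4$, $3$ and $5$ respectively. Note that $(5+\sqrt5)/2=3.618\ldots$ is less than $4$.

\begin{thm}\label{main}
There is a constant $c>0$ such that every irreducible representation $\rho:\Mod_g\to\PU(N)$ with $1<N<c\cdot4^g$ is one of the following:
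\begin{enumerate}
\item the Fibonacci representation or its complex conjugate;
\item the theta representation or its complex conjugate;
\item a Weil representation of $\Sp_{2g}(\FF_3)$;
\item a representation of dimension $3^g$ with finite image, which maps the Torelli group onto an irreducible subgroup $(\mathbb Z/3)^{2g}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{minimal}
For all sufficiently large $g$, every representation $\Mod_g\to\PU(N)$ with infinite image has $N\geq F_g$. Equality holds only for the Fibonacci representation and its complex conjugate.
\end{thm}

Along the way we obtain a characterization which does not involve the dimension.

\begin{thm}\label{twoev}
Let $g$ be sufficiently large and let $\rho:\Mod_g\to\PU(N)$ be irreducible with infinite image. If a nonseparating twist has only two eigenvalues, then $\rho$ is the Fibonacci representation or its complex conjugate.
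\end{thm}

\begin{rem}
The base $4$ in Theorem \ref{main} is optimal, since $\Sp_{2g}(\FF_2)$ has an irreducible representation of dimension $(2^g-1)(2^g-2)/6$ (see \cite{TZ}). We have not tried to optimize $c$, and the theorems say nothing about small genus.
\end{rem}

\begin{rem}
The fourth case occurs when $g\equiv1 \pmod 3$. The action on cube roots of the canonical bundle then maps $\Mod_g$ onto $\FF_3^{2g}\rtimes\Sp_{2g}(\FF_3)\subset\PU(3^g)$. We make no uniqueness claim in this case.
\end{rem}

\begin{rem}
Induction on the genus through eigenspaces of twists is the method of \cite{FH} and \cite{Ko}. Taking determinants in the lantern relation goes back to \cite{AM} and \cite{Va}. Unitary groups generated by elements with two eigenvalues are the subject of \cite{FLW}. The reconstruction from small subsurfaces in Section 4 is in the spirit of \cite{MS}.
\end{rem}

Section 2 recalls what we need about mapping class groups and normalizes the lifts of Dehn twists. Section 3 analyses modules in which twists have two eigenvalues, on surfaces with or without boundary. The theorems are proved in Section 4 and applied to linear representations in Section 5. The appendix states Wenzl's description of unitary representations of Hecke algebras, on which Section 3 relies.

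\section{Projective representations of mapping class groups}

Curves are simple closed curves up to isotopy, and $t_a$ is the Dehn twist about $a$. Let $S$ be a compact connected oriented surface of genus $h\geq3$. A \emph{chain} is a sequence of curves in which neighbours meet once and all other pairs are disjoint. A chain $c_1,\dots,c_{n-1}$ defines a homomorphism from the braid group $B_n$ to $\Mod(S)$. We use the change of coordinates principle and the following facts from \cite{FM}.

\begin{itemize}
\item $\Mod(S)$ is generated by the twists about a chain $c_1,\dots,c_{2h}$ and about finitely many other curves, each of which meets the chain in a single point, lying on $c_4$ or $c_{2h}$.
\item Any two nonseparating curves are joined by a sequence of curves in which neighbours meet once.
\item (Chain relation.) If $n$ is even, the full twist $(t_{c_1}\cdots t_{c_{n-1}})^n$ equals $t_dt_{d'}$, where $d,d'$ bound a neighbourhood of the chain. If $n$ is odd, its square is the twist about the boundary of the neighbourhood.
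\item (Lantern relation.) In a four-holed sphere, the product of the four boundary twists equals a product of three interior twists, one for each way of pairing the boundary curves.
\end{itemize}

Suppose $S$ has at most one boundary curve. By \cite{J1}, its Torelli group is normally generated by $t_dt_{d'}^{-1}$, where $d,d'$ come from a chain of three curves with connected complement. By \cite{J2}, the Torelli group modulo the separating twists is a finitely generated abelian group. By \cite{Me}, the quotient of $\Sp_{2h}(\mathbb Z)$ by the $p$-th powers of the transvections is $\Sp_{2h}(\FF_p)$.

Let now $g\geq4$ and let $\rho:\Mod_g\to\PU(V)$ be a homomorphism. It lifts to a unitary representation of the universal central extension, which is a perfect group. Using the presentation of this extension in \cite{Ge}, we choose lifts $T_a$ of the $\rho(t_a)$, with $T_a=1$ for trivial $a$, such that:
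\begin{itemize}
\item[(R1)] $\tilde fT_a\tilde f^{-1}=T_{f(a)}$ for every lift $\tilde f$ of $\rho(f)$;
\item[(R2)] the $T_a$ satisfy all lantern relations;
\item[(R3)] there is one scalar $z$ with $(T_aT_bT_{a'})^4=zT_dT_{d'}$ for all chains $a,b,a'$.
\end{itemize}
Geometrically, the extension is the fundamental group of the Hodge line bundle on $\mathcal M_g$ with its zero section removed, and the lifts are small loops around the boundary divisors. Properties (R2) and (R3) express that on a boundary stratum this bundle is the product of the Hodge line bundles of the components. By (R1), every chain gives a linear representation of a braid group on $V$.

\begin{defn}
Let $S\subset\Sigma$ be a connected subsurface. An \emph{$S$-module} is a nonzero subspace $W\subset V$ preserved by $T_a$ for all curves $a$ in $S$. The \emph{colour} of $a$ on an eigenvector is the eigenvalue of $T_a$. A tuple of colours \emph{occurs} on a tuple of disjoint curves if the joint eigenspace in $W$ is nonzero. The \emph{spectrum} of $W$ is the set of colours of a nonseparating curve of $S$.
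\end{defn}

The spectrum does not depend on the curve, by (R1). On an irreducible module the boundary twists are scalars.

\begin{lem}\label{scalar}
Let $W$ be an irreducible $S$-module, where $S$ has genus at least $3$. If $T_a=T_b$ on $W$ for two curves meeting once, then all twists of $S$, including the boundary twists, act as the identity.
\end{lem}
\begin{proof}
All nonseparating twists coincide, so they equal one scalar. A lantern relation with seven nonseparating curves shows that this scalar is $1$. Each boundary curve belongs to a lantern whose other six curves are nonseparating. The same is true of every other separating curve, using a side of genus at least $2$.
\end{proof}

\begin{lem}\label{opposite}
Let $S$ have genus $h\geq3$ and let $W$ have spectrum $\{\alpha,-\alpha\}$. Then $\dim W\geq4^{h-2}$. If $S=\Sigma$, the image of $\Mod_g$ in $\PU(W)$ is finite.
\end{lem}
\begin{proof}
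Restrict to a subsurface of genus $h$ with one boundary curve. Squares of nonseparating twists are trivial in $\PU(W)$. The full twist of $B_4$ is a product of conjugates of squares of generators, so $t_dt_{d'}$ and $t_dt_{d'}^{-1}$ are trivial too. We obtain a nontrivial projective representation of $\Sp_{2h}(\FF_2)$. Its dimension is at least $2^{h-2}(2^{h-1}-1)\geq 4^{h-2}$ by \cite{LS}.
\end{proof}

\section{Technical results}

Suppose that $W$ has spectrum $\{\alpha,\beta\}$ with $\alpha\neq\pm\beta$, and put $Q=-\alpha/\beta$. For a chain $c_1,\dots,c_{n-1}$, the operators $\sigma_i=-\beta^{-1}T_{c_i}$ form a unitary representation of $B_n$ with $(\sigma_i-Q)(\sigma_i+1)=0$. We refer to the appendix for $(k,l)$-diagrams $\lambda$, their contents $\ct(\lambda)$ and the representations $\pi_\lambda$. The main statement of this section is the following.

\begin{prop}\label{quad}
There is an absolute constant $h_0\geq5$ with the following property. Let $S$ have genus at least $h_0$ and let $W$ be an irreducible $S$-module whose spectrum consists of two numbers which are not opposite. They can be named $\alpha,\beta$ so that $Q=e^{\pm2\pi i/l}$ with $l\in\{4,6,10\}$, and so that:
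\begin{enumerate}
\item For every chain with connected complement, $W$ is a sum of representations $\pi_\lambda$ with $\lambda$ a $(2,l)$-diagram.
\item For such a chain of three curves, the colours of the boundary curves $d,d'$ are given by one of the rows below. Here ``mixed'' means $(\alpha,\beta)$ or $(\beta,\alpha)$.
\begin{center}
\begin{tabular}{c|c|ccc}
case & $l$ & $\pi_{(2,2)}$ & $\pi_{(3,1)}$ & $\pi_{(4)}$\\ \hline
I & $10$ & $(\beta,\beta)$ & $(\alpha,\alpha)$ & mixed\\
II & $4$ & $(\beta,\beta)$ & $(\alpha,\alpha)$ & absent\\
III & $6$ & $(\beta,\beta)$ & $(\alpha,\alpha)$ & $(\beta,\beta)$\\
IV & $6$ & $(\alpha,\alpha)$ & mixed & $(\alpha,\alpha)$
\end{tabular}
\end{center}
\item All boundary twists of $S$ lie in $\{1,t\}$, where $t=\alpha/\beta$ in cases I--III and $t=(\alpha/\beta)^2$ in case IV. In particular $t$ has order $3$, $4$ or $5$. In cases I--III we have $\beta=1$.
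\end{enumerate}
\end{prop}

The proof occupies Lemmas \ref{order}--\ref{boundary}, in which $S$ and $W$ are as in the proposition.

\begin{lem}\label{order}
$Q$ is a root of unity of order at most $28$.
\end{lem}
\begin{proof}
Put $q=\beta/\alpha$, and let $p\in(0,1)$ be the relative dimension of the $\beta$-eigenspace of a nonseparating twist. Choose a four-holed sphere with connected complement in the interior of $S$. Decompose $W$ into irreducible blocks under the seven twists of its lantern relation. On a block the four boundary twists are scalars, and the other three lie in the algebra generated by two projections. So blocks have dimension $1$ or $2$.

For a block, let $u$ be the number of boundary curves of colour $\beta$. Let $v$ be the sum of the relative dimensions of the $\beta$-eigenspaces of the three interior twists. Then $v\in\{0,1,2,3\}$ in dimension $1$ and $v=3/2$ in dimension $2$. Determinants in the lantern relation give
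\begin{align*}
\alpha^2=q^{\,j},\qquad j=2v-2u\in[-8,6]\cap\mathbb Z.
\end{align*}
The mean of $j$, weighted by dimension, is $6p-8p\in(-2,0)$. If $j$ were constant it would be $-1$, and every block would have $u=2$.

But among five disjoint curves with connected complement, three have the same colour on any joint eigenvector. A mapping class takes these three to boundary curves of our sphere, so some block has $u\neq2$. Hence $j$ takes two values, and $q$ has order at most $14$.
\end{proof}

Only finitely many $Q$ are possible, so we may take $h_0$ large compared with all the constants in Theorem \ref{wenzl}.

\begin{lem}\label{type}
We have $Q=e^{\pm2\pi i/l}$ with $l\geq4$. There is a single $k$, with $2\leq k\leq l-2$, such that every chain with connected complement acts through $(k,l)$-diagrams. For chains giving $B_n$ with $n\leq56$, all $(k,l)$-diagrams with $n$ boxes occur.
\end{lem}
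\begin{proof}
By Lemma \ref{scalar}, a long chain has a constituent of dimension greater than one. Theorem \ref{wenzl} then gives the form of $Q$.

Take the generators of Section 2 and decompose $W$ according to the type of its constituents under the chain $c_5,\dots,c_{2h}$. Every generator belongs to a chain containing this one. The type is inherited under restriction, so every generator preserves the decomposition. By irreducibility only one type $k$ appears.

Every chain with connected complement extends to a chain of length $2h$, and all of these are equivalent. The remaining assertions follow from the branching rule.
\end{proof}

Exchanging $\alpha$ and $\beta$ replaces $k$ by $l-k$. We name them so that $k\leq l-k$.

\begin{lem}
We have $k=2$ and $l\in\{4,6,10\}$.
\end{lem}
\begin{proof}
Take a chain of $n-1$ curves with connected complement, with $n\leq56$ even. Its boundary curves $d,d'$ are nonseparating, so $T_dT_{d'}$ has eigenvalues among $\beta^2,\alpha\beta,\alpha^2$. By the chain relation and \eqref{twist} there is a scalar $\kappa_n$ with
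\begin{align}\label{three}
\kappa_nQ^{\ct(\lambda)}\in\{1,-Q,Q^2\}
\end{align}
for all $(k,l)$-diagrams $\lambda$ with $n$ boxes. The three values correspond, in this order, to the colours $(\beta,\beta)$, mixed and $(\alpha,\alpha)$.

Let $n=4k$ and write $\lambda_i=4+w_i$, where $\sum w_i=0$ and $w_1-w_k\leq l-k$. Up to an additive constant, $\ct(\lambda)=\sum(w_i^2/2-iw_i)$.

Suppose $k\geq4$, so that $l\geq8$. The vectors
\begin{align*}
(1,1,0,\dots,0,-1,-1),\qquad(2,0,\dots,0,-1,-1),\qquad(2,0,\dots,0,-2)
\end{align*}
give $2k-2$, $2k$ and $2k+2$. Thus the set in \eqref{three} is a geometric progression of ratio $Q^2$, as well as one of ratio $-Q$. If the two middle terms agree, then $Q^2=-Q^{\pm1}$. If they differ, the set is a coset of the cube roots of unity. Either way $Q^6=1$, which is false.

Suppose $k=3$. The vectors $(0,0,0)$, $(1,0,-1)$, $(2,-1,-1)$, $(2,0,-2)$ and $(3,-1,-2)$ give $0,3,6,8,12$. The last two require $l\geq7$ and $l\geq8$ respectively. For every $l\geq7$ we get at least four residues modulo $l$, contradicting \eqref{three}. For $l=6$ the set in \eqref{three} consists of the cube roots of unity, whereas $Q^3=-1$.

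So $k=2$. The vectors $(j,-j)$ with $0\leq j\leq4$ give $0,2,6,12,20$, subject to $2j\leq l-2$. For $l\geq8$ with $l\neq10$, this yields at least four residues. For $l=7$ it yields three, so $-Q$ would be a power of $Q$, which it is not.

For $l=5$, take $n=4$. The diagrams $(2,2)$ and $(3,1)$ have contents $0$ and $2$. Since $-Q$ is not a power of $Q$, neither corresponds to mixed colours. Thus $T_d=T_{d'}$, and the Torelli group of a subsurface of genus $3$ with one boundary curve acts by scalars. In particular $(\sigma_1\sigma_2)^6$ is a scalar. But its values on $\pi_{(3)}$ and $\pi_{(2,1)}$ differ by the factor $Q^6\neq1$.
\end{proof}

For a chain $a,b,a'$, the colours of $(a,a')$ are as follows, each with multiplicity one:
\begin{align}\label{ends}
\begin{array}{ll}
\pi_{(2,2)}: & (\alpha,\alpha),\ (\beta,\beta);\\
\pi_{(3,1)}: & (\alpha,\beta),\ (\beta,\alpha),\text{ and also }(\alpha,\alpha)\text{ if }l>4;\\
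\pi_{(4)}: & (\alpha,\alpha).
\end{array}
\end{align}
The curves $a,a',d$ bound a pair of pants. All pairs of pants with three nonseparating boundary curves and connected complement are equivalent, with any ordering of their boundary. So the set of triples of colours which occur on them is invariant under permutations.

\begin{lem}\label{table}
Part 2 of Proposition \ref{quad} holds. On a pair of pants as above, $(\beta,\beta,\alpha)$ does not occur in cases I--III, and $(\beta,\beta,\beta)$ does not occur in case IV.
\end{lem}
\begin{proof}
We use \eqref{three} with $n=4$. The contents of $(2,2)$, $(3,1)$ and $(4)$ are $0$, $2$ and $6$.

If $l=10$, then $-Q=Q^6$, and multiplication by $\kappa_4$ permutes three fifth roots of unity. So $\kappa_4=1$, which is case I.

If $l=4$, then $\kappa_4=\pm1$. Since $k=l-k$, we are still free to exchange $\alpha$ and $\beta$, and we arrive at case II.

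If $l=6$, the values $\kappa_4=1$ and $\kappa_4=Q^2$ give cases III and IV. If $\kappa_4=-Q$, then $d$ has colour $\beta$ on $\pi_{(3,1)}$. By \eqref{ends}, $(\alpha,\alpha,\beta)$ then occurs on $(a,a',d)$ while $(\alpha,\beta,\alpha)$ does not. This contradicts the symmetry.

The last assertion follows because $(a,a')$ has colours $(\beta,\beta)$ only in $\pi_{(2,2)}$.
\end{proof}

In cases I--III we can restate this as the \emph{pants rule}: if one of the three curves has colour $\beta$, the other two have equal colours.

\begin{lem}\label{boundary}
Part 3 of Proposition \ref{quad} holds.
\end{lem}
\begin{proof}
Let $x_4$ be a boundary curve of $S$. Choose a four-holed sphere $X$ with boundary $x_1,x_2,x_3,x_4$ and connected complement. Let $y_{12},y_{13},y_{23}$ be its lantern curves, where $y_{ij}$ bounds a pair of pants with $x_i,x_j$. Let $W_0\neq0$ be the subspace on which $x_1,x_2$ both have colour $\beta$. It is preserved by the seven twists.

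In cases I--III, the pants rule gives $T_{y_{12}}=\beta$ and $T_{y_{13}}=T_{y_{23}}=T_{x_3}$ on $W_0$. The lantern relation becomes $T_{x_4}=\beta^{-1}T_{x_3}$, so $T_{x_4}\in\{1,\alpha/\beta\}$. The same computation applies to a sphere $X$ in the interior of $S$ with connected complement. There the pants rule for $y_{12},x_3,x_4$ also gives $T_{x_4}=T_{x_3}$, so $\beta=1$.

In case IV we have $T_{y_{12}}=\alpha$ on $W_0$. Choose a chain $x_1,b,x_2$ having $y_{12}$ as one of its boundary curves. The mapping class $t_bt_{x_1}t_{x_2}t_b$ restricts on $X$ to the half twist exchanging $x_1$ and $x_2$, so it takes one of $y_{13},y_{23}$ to the other. Its lift preserves $W_0$ and is a scalar there, because by \eqref{ends} the space $W_0$ is the tensor product of a line in $\pi_{(2,2)}$ with a multiplicity space. Hence $T_{y_{13}}=T_{y_{23}}$ on $W_0$.

Let $(x,y)$ be colours of $(x_3,y_{13})$ occurring in $W_0$. The lantern relation gives
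\begin{align*}
T_{x_4}=\frac{\alpha y^2}{\beta^2x}.
\end{align*}
By Lemma \ref{table}, $(x,y)$ is $(\beta,\alpha)$, $(\alpha,\beta)$ or $(\alpha,\alpha)$. Since $(\alpha/\beta)^3=1$, the resulting values are $1$, $1$ and $(\alpha/\beta)^2$.
\end{proof}

This proves Proposition \ref{quad}. We also need to exclude one configuration with three eigenvalues.

\begin{lem}\label{cubic}
There is no nonzero representation of $B_5$ whose restriction to $B_3$ is a multiple of one irreducible representation $U$ of dimension $3$.
\end{lem}
\begin{proof}
Suppose there is one. The full twist of $B_3$ and all its conjugates act by a scalar $\kappa$. Apply the lantern relation in the disc whose three holes surround the strands $\{1,2\}$, $\{3\}$ and $\{4\}$. It shows that the full twist of $B_4$ acts as $\kappa^2\sigma_3^2\sigma_1^{-2}$. Conjugating by the element of $B_4$ which exchanges $\sigma_1$ and $\sigma_3$, we get $\sigma_1^4=\sigma_3^4$. So $\sigma_3^4$ commutes with $\sigma_3$ and $\sigma_4$, and is therefore a scalar.

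Thus $U$ is a projective representation of the $(2,3,4)$ triangle group $S_4$. The irreducible projective representations of $S_4$ which are not linear have even dimension. After rescaling all generators, $\sigma_1$ and $\sigma_2$ therefore act on $U$ as quarter turns about two perpendicular axes.

The operators $A_i=\sigma_i^2$ are now commuting involutions, and conjugation by $\sigma_i$ takes $A_{i\pm1}$ to $A_iA_{i\pm1}$. Label their joint eigenspaces by signs $(u_1,\dots,u_5)$, up to an overall sign, with $A_i=u_iu_{i+1}$. Then $B_5$ permutes the signs. Three of five signs agree, so some nonzero vector is fixed by $A_1$ and $A_2$. But half turns about perpendicular axes have no common fixed vector.
\end{proof}

\section{Proofs of the theorems}

Throughout this section $g\geq2h_0+3$. We first identify the irreducible representations $V$ of $\Mod_g$ in the four cases of Proposition \ref{quad}.

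Cut $\Sigma$ along separating curves $s_1,\dots,s_{g-1}$ into a row of $g$ pieces of genus one. Add trivial curves $s_0,s_g$ at the ends, so that every piece is a two-holed torus. The $i$-th piece is a neighbourhood of a chain $a_i,b_i,a_i'$. The curves $a_i,a_i',a_{i+1},a_{i+1}'$ bound a four-holed sphere $X_i$. Its lantern curves are $s_i$ and two nonseparating curves $e_i,e_i'$, where $e_i$ separates $a_i,a_{i+1}$ from $a_i',a_{i+1}'$ in $X_i$. The twists about the $a_i,b_i,e_i$ are the Lickorish generators of $\Mod_g$.

\begin{prop}\label{identify}
In case I, $V$ is the Fibonacci representation or its conjugate. In case II it is the theta representation or its conjugate. In case III it factors through $\Sp_{2g}(\FF_3)$. In case IV it is as in part 4 of Theorem \ref{main}.
\end{prop}
\begin{proof}
\emph{Case I.} Here $\beta=1$ and $\alpha=e^{\pm4\pi i/5}$. We show that $\alpha$ determines $V$. This suffices, since the Fibonacci representation and its conjugate satisfy the hypotheses and realize both values.

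Apply Proposition \ref{quad} to the irreducible summands of $V$ for the larger side of $s_i$. It shows that $s_i$ has colours in $\{1,\alpha\}$. For $\varepsilon\in\{0,1\}^{g-1}$, let $V(\varepsilon)$ be the subspace on which each $s_i$ has colour $\alpha^{\varepsilon_i}$. Put $\varepsilon_0=\varepsilon_g=0$.

The Hecke algebra of $B_4$ is semisimple when $l=10$, and the chain $a_i,b_i$ acts through diagrams with at most two rows. So the chain $a_i,b_i,a_i'$ acts through $\pi_{(2,2)}$, $\pi_{(4)}$ and $\pi_{(3,1)}$. By (R3), the table in Proposition \ref{quad} applies to it as well. Hence
\begin{align*}
V(\varepsilon)=M_\varepsilon\otimes U_1\otimes\dots\otimes U_g,
\end{align*}
where $M_\varepsilon$ is a multiplicity space and $U_i$ is $\pi_{(2,2)}$, $\pi_{(4)}$ or $\pi_{(3,1)}$ according as $\varepsilon_{i-1}+\varepsilon_i$ is $0$, $1$ or $2$. By \eqref{ends}, each of these three representations has a unique line with colours $(\alpha,\alpha)$, and we fix a vector in it. This identifies $\bigoplus M_\varepsilon$ with the subspace $V_0$ on which all $a_i,a_i'$ have colour $\alpha$.

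On $V_0$, the product of the three interior twists of $X_i$ is $\alpha^4$. Each has eigenvalues in $\{1,\alpha\}$ and $\alpha$ has order $5$, so they have no common eigenvector. All irreducible blocks therefore have dimension $2$. On a block, the traces and determinants of $T_{s_i}$, $T_{e_i}$ and their product depend only on $\alpha$, and they determine the block up to isomorphism. The actions for different $i$ commute, so
\begin{align*}
V_0=M\otimes(\CC^2)^{\otimes(g-1)}
\end{align*}
for some space $M$. Fixing eigenvectors of $T_{s_i}$ in $\CC^2$ identifies every $M_\varepsilon$ with $M$. We obtain $V=M\otimes F$, where $F=\bigoplus_\varepsilon U_1\otimes\dots\otimes U_g$.

The twists about $a_i,b_i,a_i'$ act on the factor $F$ alone, by operators depending only on $\alpha$. We claim the same for $T_{e_i}$. Where one of the four boundary curves of $X_i$ has colour $1$, the pants rule expresses the colour of $e_i$ through those of the boundary curves. The subspace where all four have colour $\alpha$ is generated from $V_0$ by the twists about $a_j,b_j,a_j'$ with $j\neq i,i+1$. These commute with $T_{e_i}$, whose action on $V_0$ we already know. This proves the claim. By irreducibility $M=\CC$, and $V$ is determined.

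\emph{Case II.} Here $\beta=1$ and $\alpha=\pm i$. The only $(2,4)$-diagram with three boxes is $(2,1)$. The chains $a_i,b_i$ therefore give $V=M\otimes(\CC^2)^{\otimes g}$. By the table and \eqref{ends}, $e_i$ has colour $1$ if the colours of $a_i,a_{i+1}$ agree, and $\alpha$ otherwise. Again $M=\CC$ and $\alpha$ determines $V$. The theta representation and its conjugate realize both values.

\emph{Case III.} We have $T_d=T_{d'}$, and cubes of nonseparating twists are scalars. So $\rho$ factors through $\Sp_{2g}(\FF_3)$.

\emph{Case IV.} For odd $n\geq3$ there are two $(2,6)$-diagrams with $n$ boxes, and their contents differ by $3$. The square of the full twist is thus a scalar, and so is every separating twist. It follows that the image $A$ of the Torelli group in $\PU(V)$ is abelian. It is generated by finitely many elements $P_d=T_dT_{d'}^{-1}$, which have order $3$.

The colours $(\beta,\beta)$ do not occur on $(d,d')$, so $T_d$ is a polynomial in $P_d$. Every nonseparating curve can play the role of $d$. Since $2g+1$ nonseparating twists generate $\Mod_g$, a subgroup of $A$ of rank at most $2g+1$ acts irreducibly. An irreducible finite abelian subgroup of $\PU(N)$ has order $N^2$. Hence $A=(\mathbb Z/3)^{2r}$ and $N=3^r$, with $r\leq g$.

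Two operators $P_a,P_b$ either commute or generate the algebra of $3\times3$ matrices, with mutually unbiased eigenbases. So they commute if and only if $T_a,T_b$ do. The commutator pairing is therefore nondegenerate on the $2g$ elements $P_{a_i},P_{b_i}$, which gives $r=g$. The image of $\rho$ normalizes $A$ and is consequently finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twoev}]
The two eigenvalues are not opposite, by Lemma \ref{opposite}. Propositions \ref{quad} and \ref{identify} then leave only case I, because the image is finite in cases II--IV.
\end{proof}

We turn to the dimension estimate.

\begin{prop}\label{growth}
Let $V$ be a projective unitary representation of $\Mod_g$. Suppose the colours $(\mu_1,\mu_2)$ occur on two disjoint curves with connected complement. Then either $\dim V\geq4^{g-2-h_0}$, or $\mu_1,\mu_2\in\{1,t\}$ for some $t$ of order $3$, $4$ or $5$.
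\end{prop}
\begin{proof}
Assume that the second alternative fails. Cut $\Sigma$ along the two curves and remove a disc, obtaining a surface $S_{g-2}$. By repeatedly removing a two-holed torus next to the last boundary curve, we get surfaces $S_{g-2}\supset S_{g-3}\supset\cdots$. Here $S_h$ has genus $h$, and its boundary still contains the two original curves.

We prove by induction on $h$ that every irreducible $S_h$-module $W$ in the $(\mu_1,\mu_2)$-eigenspace has dimension at least $4^{h-h_0}$. This is clear for $h\leq h_0$. Let $h>h_0$. If $W$ has at least four irreducible summands as an $S_{h-1}$-module, the induction hypothesis gives the result.

Suppose it has at most three. Choose curves $a,b$ meeting once in $S_h\setminus S_{h-1}$. The corresponding group $B_3$ acts on the multiplicity spaces of the summands. So the distinct irreducible representations of $B_3$ in $W$ have dimensions adding up to at most $3$. They do not all have dimension $1$, since Lemma \ref{scalar} would give $\mu_1=\mu_2=1$. None has dimension $3$, by Lemma \ref{cubic}. So there is one of dimension $2$, with eigenvalues $\alpha\neq\beta$, and at most one of dimension $1$.

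If the latter had an eigenvalue $\gamma\notin\{\alpha,\beta\}$, then $T_a$ and $T_b$ would have the same $\gamma$-eigenspace. By (R1) this would hold for all pairs of curves meeting once. That eigenspace would then be a proper submodule of $W$. Hence $W$ has spectrum $\{\alpha,\beta\}$.

By our assumption on $\mu_1,\mu_2$ and part 3 of Proposition \ref{quad}, we must have $\alpha=-\beta$. Lemma \ref{opposite} gives $\dim W\geq4^{h-2}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c=4^{-2h_0-3}$, so that the statement is empty unless $g>2h_0+3$. Since $N>1$, nonseparating twists have an eigenvalue $t\neq1$. For a nonseparating curve $a$, let $W_a$ be the $t$-eigenspace of $T_a$. It is a module for the surface cut along $a$. By Proposition \ref{growth}, $t$ has order $3$, $4$ or $5$, and the spectrum of $W_a$ lies in $\{1,t\}$. By Lemma \ref{scalar}, every irreducible summand of $W_a$ has both eigenvalues, so Proposition \ref{quad} applies to it.

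Let $Y$ and $Y'$ be the subsurfaces formed by the first and the last $h_0$ handles. Let $V_Y$ be the sum of the $W_b$ over all nonseparating curves $b$ in $Y$, and define $V_{Y'}$ likewise.

Take a nonseparating curve $a$ in $Y'$. By part 1 of Proposition \ref{quad}, a long chain in $Y$ fixes no nonzero vector of $W_a$. The nonseparating twists of $Y$ have only the eigenvalues $1$ and $t$ on $W_a$, so their $t$-eigenvectors span $W_a$. Thus $V_{Y'}\subset V_Y$, and by symmetry $V_Y=V_{Y'}$.

Each Lickorish generator is disjoint from $Y$ or from $Y'$, so it preserves this nonzero subspace. By irreducibility $V=V_{Y'}$. On $V_{Y'}$ the nonseparating twists of $Y$ have eigenvalues $1$ and $t$ only. So $V$ has spectrum $\{1,t\}$, and Propositions \ref{quad} and \ref{identify} apply to $V$.

It remains to treat case III. The Schur multiplier of $\Sp_{2g}(\FF_3)$ is trivial. By \cite{TZ}, its nontrivial irreducible representations of dimension less than $(3^g-1)(3^g-3)/8$ are the four Weil representations. This bound exceeds $c\cdot4^g$.
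\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
Take $g$ so large that $F_g<c\cdot4^g$, and suppose $N\leq F_g$. Lift the representation to the universal central extension and decompose it into irreducible summands. The extension is perfect, so each summand has determinant one. A summand with finite projective image therefore has finite image, and so some summand has infinite projective image. By Theorem \ref{main} it is the Fibonacci representation or its conjugate, and it exhausts the space.
\end{proof}

\section{Applications to local systems on $\mathcal M_g$}

Unitary local systems on the moduli stack $\mathcal M_g$ correspond to linear unitary representations of $\Mod_g$. Let $c$ be the constant of Theorem \ref{main}.

\begin{cor}
Every unitary local system on $\mathcal M_g$ of rank less than $c\cdot4^g$ has finite monodromy. For large $g$, the least rank of a nontrivial unitary local system is $(3^g-1)/2$.
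\end{cor}
\begin{proof}
We may assume the representation $\rho$ is irreducible. We can take $T_a=\rho(t_a)$, so that $z=1$ in (R3). In cases I and II, evaluating (R3) on $\pi_{(2,2)}$ with the help of \eqref{twist} gives $z=\alpha^6\neq1$. Only the last two families of Theorem \ref{main} remain. They have finite projective image, hence finite image because $\Mod_g$ is perfect. The smaller Weil representations are linear and attain the stated rank.
\end{proof}

\begin{cor}
For large $g$, the least $N$ admitting a nontrivial homomorphism $\Mod_g\to\PU(N)$ is $2^g$. It is attained only by the theta representation and its conjugate.
\end{cor}
\begin{proof}
Since $\Mod_g$ is perfect, a nontrivial projective representation has an irreducible summand of dimension greater than one. Apply Theorem \ref{main} to that summand.
\end{proof}

\appendix
\section{Unitary representations of Hecke algebras}

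Let $Q$ be a root of unity of order $l\geq3$. We consider representations of $B_n$ in which $(\sigma_i-Q)(\sigma_i+1)=0$.

\begin{defn}
A \emph{$(k,l)$-diagram} is a Young diagram $\lambda$ with at most $k$ rows and $\lambda_1-\lambda_k\leq l-k$. Its \emph{content} $\ct(\lambda)$ is the sum of $j-i$ over its boxes, where $i$ is the row and $j$ the column.
\end{defn}

To a $(k,l)$-diagram with $n$ boxes, \cite{We} associates an irreducible representation $\pi_\lambda$ of $B_n$, which we say has \emph{type} $k$. Its restriction to $B_{n-1}$ is the sum of the $\pi_\mu$, over the $(k,l)$-diagrams $\mu$ obtained by removing one box. The full twist acts by
\begin{align}\label{twist}
(\sigma_1\cdots\sigma_{n-1})^n=Q^{\binom n2+\ct(\lambda)}.
\end{align}
Types $1$ and $l-1$ are the one dimensional representations $\sigma_i=Q$ and $\sigma_i=-1$.

\begin{thm}[\cite{We}, \cite{Ru}]\label{wenzl}
There is a constant $n_0$, depending only on $l$, such that for $n\geq n_0$:
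\begin{enumerate}
\item Every irreducible unitary representation of $B_n$ satisfying the quadratic relation is some $\pi_\lambda$. If its dimension exceeds one, then $2\leq k\leq l-2$ and $Q=e^{\pm2\pi i/l}$.
\item For $m\leq n-n_0$, the restriction of $\pi_\lambda$ to $B_m$ contains $\pi_\mu$ for every $(k,l)$-diagram $\mu$ with $m$ boxes.
\item The type is determined by the representation. Exchanging the roles of the two eigenvalues replaces $(Q,k)$ by $(Q^{-1},l-k)$.
\end{enumerate}
\end{thm}

We indicate how this formulation follows from the references. In a unitary representation the Jucys--Murphy elements are commuting unitaries, hence simultaneously diagonalizable. By \cite{Ru}, the irreducible modules with this property are the $\pi_\lambda$. Part 2 is the iterated branching rule.

Suppose two boxes whose contents differ by $d$ can be added to a diagram in either order. In the seminormal form of \cite{We}, unitarity then requires $|Q^d-1|\geq|Q-1|$. For $2\leq k\leq l-2$, adding boxes to the first row and first column of a hook realizes every $d$ with $2\leq d\leq l-2$. This forces $Q=e^{\pm2\pi i/l}$.

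Finally, when the dimension exceeds one, $k$ is the largest $m$ for which $B_m$ has a nonzero vector with all $\sigma_i=-1$. Likewise $l-k$ is the largest $m$ for which it has one with all $\sigma_i=Q$. This gives part 3.

\end{document}
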